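\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\mL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title{A Boltzmann Equation for Particle Orientations\\ in Dilute Suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ rigid axisymmetric particles, at volume fraction of order $\phi\ll1$, in a periodic Stokes flow driven by a planar hyperbolic flow. In existing derivations of Doi type models for dilute suspensions, interactions have a vanishing effect on the orientations. We reach the time scale $1/\phi$, on which their effect is of order one, and show that the empirical measure of the orientations asymptotically solves a Boltzmann equation without cutoff, for arbitrarily long kinetic times. Only the initial positions are random. The main hypothesis is that almost every encounter of two particles ends in a nondegenerate separation. We verify it, with $N$ up to a small power of $1/\phi$, for general shapes with a suitable short-range repulsion, and for nearly spherical particles with purely hydrodynamic interactions. In the second case the particle system is reversible, and its limit is a Doi equation with an irreversible rotary diffusion comparable to the square root of the Laplacian.
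\end{abstract}

\tableofcontents

\section{Introduction}

Doi type models \cite{DE} describe a suspension of small axisymmetric particles through the distribution of their positions and orientations. For non-Brownian particles spread homogeneously in a linear flow $q\mapsto Aq$, they reduce to Jeffery's equation
\begin{equation}\label{jeffery}
\partial_tf+\dv_\xi\big((M(\xi)A)\xi\,f\big)=0,\qquad \xi\in\Sp,
\end{equation}
with $M$ as in Subsection~\ref{sec:tensors}. In many flows all solutions of \eqref{jeffery} are periodic in time, so that the model cannot tell which orientations are eventually selected. The selection is commonly attributed to hydrodynamic interactions. These act at a rate proportional to the volume fraction $\phi$, and have to be followed up to times of order $1/\phi$. Our purpose is to do so, starting from the Stokes equations.

\medskip
We impose the velocity gradient $A=E+\Omega$, where
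\[
E=\sqrt{1+\omega^2}\,\diag(1,-1,0),\qquad \Omega=\omega\,(e_2\otimes e_1-e_1\otimes e_2),\qquad\omega\in\R .
\]
Up to a rotation and a change of time unit, this covers all planar linear flows with hyperbolic streamlines. We denote by $(x,y,z)$ the coordinates of $q\in\R^3$ in an eigenbasis of determinant one, so that $e^{tA}q=(e^tx,e^{-t}y,z)$. For $\omega=0$ we take the canonical basis.

The suspension is periodic with respect to a lattice $\Lambda_t=Le^{tA}\Lambda$ carried by the flow, where $L$ is large and $\Lambda$ has covolume one. We set $\T_t=\R^3/\Lambda_t$. Writing $\nu\cdot q=\nu_xx+\nu_yy+\nu_zz$, we assume that the dual lattice satisfies
\begin{equation}\label{H1}\tag{H1}
\inf_{\nu\in\Lambda^*\setminus\{0\}}|\nu_x\nu_y\nu_z|>0 .
\end{equation}
An example of such a $\Lambda^*$ is the ring of integers of a totally real cubic field, embedded in $\R^3$ and rescaled. Cells of this type are the generalized Kraynik--Reinelt cells used in simulations \cite{KR,Dob}. The infimum is invariant under the flow, so by Mahler's criterion $e^{tA}\Lambda$ stays in a compact set of lattices.

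The reference particle $\mB$ is a smooth compact connected body, invariant under rotations about $e_3$, with $\mB=-\mB$. The particle $\mB_i$ is a copy of $\mB$ with centre $X_i$ and axis $\xi_i$, for $1\le i\le N$. We set
\[
\phi=N/L^3 .
\]
If $\mB$ is the unit ball and $\omega=0$, we also allow the particles to be stretched along their axis by the factor $1+\alpha\phi$, with $\alpha\in\R$ fixed. In all other cases $\alpha=0$. The motion is determined by
\begin{equation}\label{main}
\begin{aligned}
&-\Delta u+\nabla\pi=0,\quad\dv u=0\qquad\text{outside the particles and their periodic images},\\
&u-Aq\ \text{and}\ \pi\ \text{are $\Lambda_t$-periodic},\qquad \textstyle\int_{\T_t}(u-Aq)=0,\\
&u=\dot X_i+\Omega_i\times(q-X_i)\ \text{in }\mB_i,\qquad \dot\xi_i=\Omega_i\times\xi_i,\\
&\int_{\partial\mB_i}\sigma n=-\sum_{j\ne i}\mathsf F(X_i-X_j,\xi_i,\xi_j),\qquad\int_{\partial\mB_i}(q-X_i)\times\sigma n=0 .
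\end{aligned}
\end{equation}
Here $\sigma=\nabla u+\nabla u^T-\pi\,\mathrm{Id}$, $n$ points into the fluid, and $X_i-X_j$ refers to the nearest image. The pair force $\mathsf F$ is smooth, compactly supported in $q$, and satisfies $\mathsf F(-q,\xi_*,\xi)=-\mathsf F(q,\xi,\xi_*)$. Purely hydrodynamic interactions correspond to $\mathsf F=0$. The solution exists until two particles touch.

Let $\beta$ be the Bretherton constant of $\mB$, and $\mathcal J_t$ the flow on $\Sp$ associated with \eqref{jeffery}. We assume that the Jeffery orbits are closed:
\begin{equation}\label{H2}\tag{H2}
\omega^2>\beta^2(1+\omega^2)\qquad\text{or}\qquad\omega=\beta=0 .
\end{equation}
For any spheroid this holds when $|\omega|$ is large enough. In the first case $\mathcal J_t$ has a period $P$. In the second it is the identity, and we put $P=1$. The initial orientations are arbitrary and deterministic, while
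\begin{equation}\label{H3}\tag{H3}
\text{$(X_i(0))_i$ has a density at most $C$ with respect to the uniform law on $\T_0^N$.}
\end{equation}
We factor out the fast rotation, and study the empirical measure in the kinetic time $\tau=\phi t$:
\[
\eta_i(t)=\mathcal J_{-t}\,\xi_i(t),\qquad f_N(\tau)=\frac1N\sum_{i=1}^N\delta_{\eta_i(\tau/\phi)} .
\]
According to \eqref{jeffery}, $f_N$ would be constant.

\subsection{Previous results}

Effective equations for moving spheres in Stokes flow were derived in \cite{Hof,Mec,HS}; see \cite{DG} for a review that includes the static theory. Duerinckx \cite{Due} obtained Doi type models for non-spherical particles. H\"ofer, Mecherbet and Schubert \cite{HMS} showed, for a related model, that no mean-field equation captures the orientations at order $\phi$. G\'erard-Varet and H\"ofer \cite{GH} then identified the missing $O(\phi)$ term, which depends on the pair correlation of the initial data. The results \cite{Due,GH} allow for many more particles than ours, and for inhomogeneous flows. However, they hold on bounded time intervals, during which the particles stay far apart and the correction tends to zero. Their constants grow exponentially in time. On the scale $1/\phi$ every particle undergoes close encounters, and we know of no earlier derivation of a kinetic equation from \eqref{main} in this regime.

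In the physics literature the indeterminacy of the orbits goes back to Jeffery \cite{Jef}. Leal and Hinch \cite{LH} resolved it by weak Brownian motion. Folgar and Tucker \cite{FT} modelled interactions by adding a Laplacian to \eqref{jeffery}, and formal computations of the orientational dispersion due to hydrodynamic interactions can be found in \cite{SK,RKS}.

We use several known ideas. The divergence of the collision integral is removed by subtracting the first reflection, as in Batchelor and Green \cite{BG2}. The pieces of Section~\ref{sec:random} are a version of Dolgopyat's standard pairs \cite{Dol}. Chaotic systems with weak or rare interactions were studied in \cite{DL,KL}, and lattices satisfying \eqref{H1} in \cite{Skr}. The limit has the spatially homogeneous form considered by Kac \cite{Kac}.

\subsection{Outline of the paper}

The results are stated in Section~\ref{sec:results}. Their proof has four steps.

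\smallskip
\textbf{Step 1, Section~\ref{sec:det}.} The method of reflections reduces the dynamics to that of a single pair, as long as only one pair is close. Distant encounters are treated perturbatively.

\smallskip
\textbf{Step 2, Subsection~\ref{sec:trunc}.} The stretching of the flow prevents any comparison of trajectories over long times, but it also supplies randomness. Conditionally on the past, the coordinates $x_i$ are nearly uniform on a small cube. The flow stretches this cube until it equidistributes in $\T_t^N$.

\smallskip
\textbf{Step 3, Subsection~\ref{sec:passage}.} We show that this property of the conditional law survives a close encounter.

\smallskip
\textbf{Step 4, Subsections~\ref{sec:step} and~\ref{sec:conclusion}.} We compute the mean and variance of the increments of $f_N$, and conclude by a martingale argument.

\smallskip
The hypothesis on pair encounters is verified in Section~\ref{sec:examples}.

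\subsection{The tensors $M(\xi)$ and $S(\xi)$}\label{sec:tensors}

An isolated particle in a linear flow with trace-free gradient $B$ moves with the velocity at its centre, and rotates according to \cite{Jef,Bre}
\[
\dot\xi=(M(\xi)B)\xi=B_{\rm skew}\xi+\beta\big(B_{\rm sym}\xi-(\xi\cdot B\xi)\xi\big).
\]
A spheroid of aspect ratio $k$ has $\beta=(k^2-1)/(k^2+1)$. Far from the particle, the disturbance is to leading order $G*\dv(\Sigma\,\delta_0)$, where $G$ is the Oseen tensor and $\Sigma=S(\xi)B_{\rm sym}$ is the trace-free symmetric stresslet. We write $\nabla^2G\,\Sigma$ for the gradient of this field. It is homogeneous of degree $-3$ and has mean zero on spheres. For the unit ball, $S=\frac{20\pi}3\mathrm{Id}$. Finally, $M_{\rm tr}(\xi)$ denotes the translational mobility matrix, and $e(\xi)=E\xi-(\xi\cdot E\xi)\xi$.

\section{Main results}\label{sec:results}

\subsection{The kinetic limit}

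Consider two particles alone in $\R^3$, with $\alpha=0$. Their relative position $q$ and their reduced orientations $\eta,\eta_*$ solve a closed system, $P$-periodic in time, which we call the \emph{pair system}:
\begin{equation}\label{pair}
\dot q=Aq+w,\qquad\dot\eta=\theta,\qquad\dot\eta_*=\theta_* .
\end{equation}
The terms $w,\theta,\theta_*$ and their derivatives are $O(|q|^{-2})$. Let $p=(p_x,p_y,p_z)$ belong to
\[
\mD=\{p\in\R^3:1\le|p_y|<e^P\},
\]
which is a fundamental domain for $e^{PA}$. By the contraction principle, there is a unique solution of \eqref{pair} equal to $(e^{tA}p,\eta,\eta_*)+o(e^t)$ as $t\to-\infty$, and it depends smoothly on the data. We call it the \emph{incoming solution}. It \emph{scatters} if it exists for all times and $|x(t)|\to\infty$. In that case the limits
\[
x^+=\lim_{t\to\infty}e^{-t}x(t),\qquad\eta^+=\lim_{t\to\infty}\eta(t)
\]
exist. The scattering data form an open set, on which $x^+$ and $\eta^+$ are $C^1$. Our last assumption is:
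\begin{equation}\label{H4}\tag{H4}
\text{for all $\eta,\eta_*$ and almost all $p$, the incoming solution scatters and }\ \partial x^+/\partial p_x\ne0 .
\end{equation}

Let $\Theta(t,q,\eta,\eta_*)$ and $V_t(\eta,\eta_*)$ be the expressions, in the variables $\eta=\mathcal J_{-t}\xi$ and $\eta_*=\mathcal J_{-t}\xi_*$, of the vector fields
\[
\big(M(\xi)[\nabla^2G(q)S(\xi_*)E]\big)\xi\qquad\text{and}\qquad\tfrac15\big(M(\xi)[S(\xi_*)E]\big)\xi .
\]
The first is the singular interaction studied in \cite{GH}. The second is the local field in a spherical cavity. Fix a smooth radial $\chi:\R^3\to[0,1]$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. We set
\[
\kappa_r(p,\eta,\eta_*)=\int_\R\big(1-\chi(e^{tA}p/r)\big)\,\Theta(t,e^{tA}p,\eta,\eta_*)\dd t,\qquad V=\alpha\,e(\eta)+\frac1P\int_0^PV_t\dd t .
\]
For $\varphi\in C^2(\Sp)$, the collision operator is
\begin{equation}\label{Q}
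Q\varphi(\eta,\eta_*)=V\cdot\nabla\varphi(\eta)+\frac1P\int_\mD\Big(\varphi(\eta^+)-\varphi(\eta)-\kappa_1\cdot\nabla\varphi(\eta)\Big)\dd p .
\end{equation}
By Lemma~\ref{lem:Q}, the integral converges absolutely and $Q\varphi$ is continuous. The associated Boltzmann equation is
\begin{equation}\label{boltzmann}
\frac{\mathrm d}{\mathrm d\tau}\langle f,\varphi\rangle=\langle f\otimes f,Q\varphi\rangle\qquad\text{for all }\varphi\in C^2(\Sp).
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{H1}--\eqref{H4}. There is a function $N_*(L)\to\infty$ with the following property. Let $L\to\infty$ and $N\to\infty$ with $N\le N_*(L)$, and let $\tau_*>0$ be arbitrary. Then, with probability tending to one, no particles touch before time $\tau_*/\phi$. Moreover, for every $\varphi\in C^2(\Sp)$,
\begin{equation}\label{conv}
\sup_{\tau\le\tau_*}\Big|\langle f_N(\tau)-f_N(0),\varphi\rangle-\int_0^\tau\langle f_N\otimes f_N,Q\varphi\rangle\dd\tau'\Big|\longrightarrow0\quad\text{in probability.}
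\end{equation}
In particular, $f_N$ is tight in $C([0,\tau_*];\mathcal P(\Sp))$, and every limit in law almost surely solves \eqref{boltzmann}.
\end{theorem}

\subsection{Further results for two classes of particles}

We first consider purely hydrodynamic interactions. For two spheres, an encounter acts on the orientation by a rotation that depends only on $p$, say $\eta^+=\mathsf R_p\eta$.

\begin{theorem}\label{thm:spheres}
Let $\mathsf F=0$ and $\omega=0$, let the particles be spheroids with semi-axes $1,1,1+\alpha\phi$, and assume \eqref{H1} and \eqref{H3}. Then \eqref{H4} holds, and one can take $N_*=L^\gamma$ for some $\gamma>0$. If $f_N(0)\rightharpoonup f^0$, then $f_N$ converges in probability, locally uniformly in $\tau$, to the unique solution of
\begin{equation}\label{doi}
\partial_\tau f+\alpha\dv_\xi\big(e(\xi)f\big)=\mL^*f,\quad f(0)=f^0,\qquad
\mL\varphi=\lim_{r\to\infty}\int_{\mD\cap\{|p_x|\le r^2,\,|p_z|\le r\}}(\varphi\circ\mathsf R_p-\varphi)\dd p .
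\end{equation}
The operator $\mL$ satisfies
\begin{equation}\label{half}
c\|\varphi\|_{\dot H^{1/2}(\Sp)}^2\le-\int_{\Sp}\varphi\,\mL\varphi\le C\|\varphi\|^2_{\dot H^{1/2}(\Sp)} .
\end{equation}
If $\alpha=0$, then $f(\tau)$ converges exponentially fast to the uniform distribution.
\end{theorem}

When $\mathsf F=0$, changing $A$ into $-A$ makes the particles retrace their paths. The limit \eqref{doi} is nevertheless dissipative. By \eqref{half}, its rotary diffusion is not the Laplacian of the Folgar--Tucker model.

For general shapes we add a repulsion. Fix a smooth, compactly supported function $k$ on $[0,\infty)$ with $k=2$ on $[0,1]$ and $0\le-rk'(r)\le\frac12$. Let $|q|_A^2=x^2+y^2+z^2$ and
\begin{equation}\label{force}
\mathsf F(q,\xi,\xi_*)=k(|q|_A/\lambda)\,\big(M_{\rm tr}(\xi)+M_{\rm tr}(\xi_*)\big)^{-1}q .
\end{equation}
To leading order, this force drives two nearby particles apart along their line of centres.

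\begin{theorem}\label{thm:shapes}
Let $\mB$ and $\omega$ be arbitrary, subject to \eqref{H2}, and let $\mathsf F$ be given by \eqref{force} with $\lambda$ fixed and large enough. Then \eqref{H4} holds, and one can take $N_*=L^\gamma$ in Theorem~\ref{thm:main}, for some $\gamma>0$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The exponent $\gamma$ is small. In our regime, three particles are never close to each other, with high probability. We do not treat the thermodynamic limit at fixed $\phi$, nor simple shear, which has no exponential stretching.
\item We prove uniqueness only for \eqref{doi}, and not for the nonlinear equation \eqref{boltzmann}. We do not know whether \eqref{H4} holds for fixed non-spherical shapes when $\mathsf F=0$.
\item Theorem~\ref{thm:spheres} uses the classical properties \eqref{BG} of the two-sphere mobility functions. These were obtained by evaluating exact series solutions, and we quote them. Theorems~\ref{thm:main} and~\ref{thm:shapes} do not use them. With the force \eqref{force}, the conclusions of Theorem~\ref{thm:spheres} hold independently of \eqref{BG}.
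\end{enumerate}
\end{remark}

\section{Proof of the deterministic estimates}\label{sec:det}

\subsection{Approximation of the velocities through the method of reflections}

We write \eqref{main} as $\dot X_i=AX_i+w_i$, $\dot\eta_i=\theta_i$, and call $W=(w_i,\theta_i)_i$ the interaction field. It is extended smoothly to $\eta_i$ near $\Sp$. We use the maximum norm over $i$ and the associated operator norms. Let $d_{ij}$ be the distance of $X_i$ and $X_j$ in $\T_t$, and $d=\min_{i\ne j}d_{ij}$. We denote by $W^{ij}$ the field for which $i$ and $j$ follow the pair system and the other particles do not interact. Let $G_t$ be the periodic Oseen tensor with mean zero, and let $\Theta^{\rm per}_{ij}$ be $\Theta(t,X_i-X_j,\eta_i,\eta_j)$ with $G$ replaced by $G_t$.

\begin{lemma}\label{lem:hydro}
There are constants $C,K_0$ such that the following holds, for $0<h\le1$.
\begin{enumerate}
\item[(i)] If the gap between $i$ and $j$ is at least $h$, the derivatives of $W^{ij}$ of order at most $3$ are bounded by $Ch^{-C}$. If $|q|\ge K_0$, they are bounded by $C|q|^{-2}$, and $\theta=\Theta+O(|q|^{-4})$ in \eqref{pair}.
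\item[(ii)] If $d\ge C\sqrt N$, the derivatives of $W$ of order at most $2$ are bounded by $CNd^{-2}$, and
\[
\Big|\theta_i-\alpha\phi\,e(\eta_i)-\sum_{j\ne i}\Theta^{\rm per}_{ij}\Big|\le C\big(L^{-3}+N^2d^{-4}\big).
\]
\item[(iii)] Let $Ch^{-C}N\le R^2\le L$. If $d_{ij}\le R$, the gap between $i$ and $j$ is at least $h$, and all other distances are at least $R$, then the derivatives of $W-W^{ij}$ of order at most $2$ are bounded by $Ch^{-C}NR^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Response of a cluster.} Take $K_0$ much larger than the particles and the range of $\mathsf F$. A cluster $c$ is a single particle, or a pair at distance at most $K_0$. It lies in a ball $B_c$ of fixed radius, centred at one of its particles $X_c$. Given a Stokes flow $U$ in $2B_c$, there is a unique flow $v\in\dot H^1(\R^3)$ such that $U+v$ satisfies the rigidity and balance conditions on $c$. It has the form $v=G*\mathsf f_c[U]$, where the distribution $\mathsf f_c[U]$ is supported in the cluster and has zero total force. Both $\mathsf f_c[U]\in H^{-4}$ and the particle velocities relative to $U(X_c)$ are affine functions of $\nabla U\in L^2(2B_c)$.

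These affine maps are $C^3$ in the relative position, the orientations and the stretching factor, with norms $O(h^{-C})$. Indeed, any configuration close to a given one is its image under a diffeomorphism that is affine on each particle and equals the identity outside $B_c$. The derivatives of this diffeomorphism, in space and in the parameters, are $O(h^{-C})$. Apply the Piola transform to the Dirichlet problems that define the resistance matrix and the forces exerted by $U$. They become coercive problems on a fixed space of solenoidal fields, with smooth coefficients. Their data have solenoidal extensions of norm $O(h^{-C})$, obtained by cutting off a vector potential near each particle. The resistance matrix is bounded below by Sobolev's inequality. Differentiating these linear problems gives the claim.

\smallskip
\emph{Step 2: Reflections.} The solution of \eqref{main} is $u=Aq+\sum_cG_t*\mathsf f_c$, where $\mathsf f_c=\mathsf f_c[U_c]$ and
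\begin{equation}\label{reflections}
U_c=Aq+(G_t-G)*\mathsf f_c+\sum_{c'\ne c}G_t*\mathsf f_{c'}\qquad\text{in }2B_c .
\end{equation}
The lattices $\Lambda_t/L$ lie in a compact set, and the total forces vanish. Hence a cluster $c'$ at distance $r$ contributes $O(r^{-2-n}\|\mathsf f_{c'}\|)$ to $\nabla^nU_c$, and the second term in \eqref{reflections} contributes $O(L^{-2-n}\|\mathsf f_c\|)$. Under the assumptions of (ii) or (iii), we can thus solve \eqref{reflections} for the gradients $\nabla U_c$ by a Neumann series, and differentiate it term by term. In (iii), if $d_{ij}>K_0$, we count $i$ and $j$ as two clusters; their mutual reflections converge because $K_0$ is large. The terms that involve only $i$, $j$ and the kernel $G$ sum to $W^{ij}$. The remaining ones sum to $O(h^{-C}NR^{-2})$. The stretching contributes $O(h^{-C}\phi)$, which is smaller. This proves (iii) and the bounds on derivatives in (i) and (ii).

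For a single particle, $\mathsf f_c[U]$ equals $\dv(S(\xi)(\nabla U)_{\rm sym}(X_c)\delta_{X_c})$ and $\dot\xi$ equals $(M(\xi)\nabla U(X_c))\xi$, up to terms involving one more derivative of $U$ or of the kernel. The first reflection therefore contributes $\sum_j\Theta^{\rm per}_{ij}+O(Nd^{-4})$ to $\theta_i$. The later reflections contribute $O(N^2d^{-6})$, and the particle's own images $O(L^{-3})$. The stretched ball has Bretherton constant $\alpha\phi+O(\phi^2)$, and $\phi\le CNd^{-3}$. This gives the expansions in (i) and (ii).
\end{proof}

\subsection{Distant encounters}

For $p\in\mD$, let $b=|p_x|^{1/2}+|p_z|$ and $q^0(t)=e^{tA}p$. Then $|q^0(t)|\simeq e^t|p_x|+e^{-t}+|p_z|\ge cb$, and the set $\{b\le r\}$ has measure $O(r^3)$. Integrating in time, we find for $r\ge1$
\begin{equation}\label{kappa}
|\kappa_r|\le C(r+b)^{-3}\log\frac{2(r+b)^2}{|p_x|} .
\end{equation}

\begin{lemma}\label{lem:distant}
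There is $K$ such that, for all $\eta,\eta_*$, the following holds.
\begin{enumerate}
\item[(i)] If $|p_x|\ge1$ and $b\ge K$, the incoming solution scatters, $\partial x^+/\partial p_x\in[\frac12,2]$, and
\[
|q-q^0|\le Cb^{-1}\log b\;|q^0|,\qquad|\eta^+-\eta-\kappa_1|\le Cb^{-4}\log^2b .
\]
\item[(ii)] Fix $p_y$, $|p_z|\ge K$ and $1\le t_*\le|p_z|$. For all $p_x$ outside a set of measure $C|p_z|e^{-t_*}$, the incoming solution scatters, $\partial x^+/\partial p_x\in[\frac12,2]$, and
\[
|q|\ge c|p_z|,\qquad|x(t_*)|\ge|p_z|,\qquad|\eta^+-\eta|\le C(t_*+\log|p_z|)\,|p_z|^{-3} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I(t)=\int_{-\infty}^t|q|^{-2}$. As long as $|q|\ge K_0$ and $I$ is small, Duhamel's formula and Gronwall's lemma give
\begin{gather*}
|y(t)-e^{-t}p_y|+|z(t)-p_z|\le CI,\qquad|e^{-t}x(t)-p_x|\le C\int_{-\infty}^te^{-t'}|q|^{-2}\dd t',\\
\big|e^{-t}\partial_{p_x}(x,y,z,\eta,\eta_*)-(1,0,0,0,0)\big|\le CI .
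\end{gather*}
In case (i), we have $e^{-t}\le C|q^0|$ and $\int_\R|q^0|^{-n}\dd t\le Cb^{-n}\log b$ for $n\ge1$. As long as $|q|\ge\frac12|q^0|$, we deduce that $|e^{-t}x(t)-p_x|\le Cb^{-1}\log b\,|p_x|$. This yields the bound on $q-q^0$, for all times by continuity. It follows that $|\eta(t)-\eta|\le Cb^{-3}\log b$, and likewise for $\eta_*$. Inserting these bounds into $\dot\eta=\Theta+O(|q|^{-4})$ gives the estimate on $\eta^+$.

In case (ii), a continuity argument gives $|q|\ge c(e^{-t}+|p_z|)$ up to time $t_*$, for every $p_x$. Thus $I(t_*)\le C(t_*+\log|p_z|)p_z^{-2}$ is small, and $\partial_{p_x}x(t_*)\ge\frac12e^{t_*}$. Hence $|x(t_*)|\ge|p_z|$ outside a set of the stated measure. In that case $|x(t)|\ge\frac12|p_z|e^{t-t_*}$ for $t\ge t_*$, and the remaining claims follow.
\end{proof}

We fix $K$ large enough, here and below, and set $\mD_\rho=\{p\in\mD:|p_x|\le K\rho^2,\ |p_z|\le K\rho\}$.

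\begin{lemma}\label{lem:Q}
Under \eqref{H4}, the integral in \eqref{Q} converges absolutely, with tails that are small uniformly in $(\eta,\eta_*)$, and $Q\varphi$ is continuous. Moreover, for $\rho\ge2$,
\begin{equation}\label{moments}
\int_\mD|\eta^+-\eta|^2\dd p\le C,\qquad\int_{\mD_\rho}\big(|\eta^+-\eta|+|\kappa_\rho|\big)\dd p\le C\log\rho,\qquad\int_{\mD_\rho}(\kappa_1-\kappa_\rho)\dd p=0 .
\end{equation}
\end{lemma}

\begin{proof}
For bounded $b$, the integrand in \eqref{Q} is $O(1+|\log|p_x||)$. For large $b$ and $|p_x|\ge1$, it is $O(b^{-4}\log^2b)$ by Lemma~\ref{lem:distant}(i). For large $|p_z|$, its absolute integral over $|p_x|\le1$ is $O(|p_z|^{-3}\log|p_z|)$, by \eqref{kappa} and Lemma~\ref{lem:distant}(ii) with $t_*=10\log|p_z|$. The same bounds give the two inequalities in \eqref{moments}. Continuity follows by dominated convergence on bounded sets, since $\eta^+$ is continuous on the open set of scattering data. Finally, $\kappa_1-\kappa_\rho$ is supported in $\mD_\rho$, and $\mD$ is a fundamental domain. So the last integral equals $\int_0^P\int_{\R^3}(\chi(q/\rho)-\chi(q))\Theta\dd q\dd t$, which vanishes because $\Theta$ has mean zero on spheres.
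\end{proof}

\subsection{Regular encounters}

Fix an exponent $a\ge20$. Given $(\eta,\eta_*)$, we call $p\in\mD_\rho$ \emph{regular} if the incoming solution satisfies:
\begin{itemize}
\item on $[-2\log\rho,10\log\rho]$ the gap is at least $\rho^{-a}$, and the linearized flow of \eqref{pair} between any two times has norm at most $\rho^a$;
\item $|x(10\log\rho)|\ge\rho^2$, so that the solution scatters, and $|\partial x^+/\partial p_x|\ge\rho^{-a}$.
\end{itemize}
Let $m(\rho)$ be the supremum over $(\eta,\eta_*)$ of the measure of the irregular points of $\mD_\rho$.

\begin{lemma}\label{lem:m}
Under \eqref{H4}, $m(\rho)\to0$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
Let $K'$ be large. On any compact set of nondegenerate scattering data, the gap and $|\partial x^+/\partial p_x|$ are bounded below, and the linearized flow is $O(\rho^{12})$. All such data are thus regular for large $\rho$. These data form an open set, whose sections at fixed $(\eta,\eta_*)$ have full measure. By compactness of $\Sp\times\Sp$, the irregular part of $\{b\le K'\}$ therefore has measure $o(1)$, uniformly in $(\eta,\eta_*)$. Points with $b>K'$ and $|p_x|\ge1$ are regular by Lemma~\ref{lem:distant}(i). For the remaining points, we use Lemma~\ref{lem:distant}(ii) with $t_*=\min\{|p_z|,7\log\rho\}$. The irregular ones have measure at most $C\int_{K'-1}^{K\rho}r(e^{-r}+\rho^{-7})\dd r$. Let $\rho\to\infty$ and then $K'\to\infty$.
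\end{proof}

\section{Proof of the kinetic limit}\label{sec:random}

By \eqref{H3}, we may assume that the initial positions are independent and uniform. We use the scales
\[
\rho\simeq L^\epsilon,\qquad\iota=\rho^{-3/2},\qquad T\simeq\log^2L,\qquad T_1\simeq\rho^4,\qquad\delta=L^{-1/100},\qquad R=L^{1/30},
\]
where $2\log\rho$ and $T$ are multiples of $P$, and $T_1$ is a multiple of $T$. The exponent $\epsilon$ is fixed last, so small that every power $\rho^C$ below is at most $L^{1/1000}$. We define
\begin{equation}\label{Nstar}
N_*=\min\{\rho^{1/10},m(\rho)^{-1/2}\} .
\end{equation}
A quantity is \emph{negligible} if it is $O(L^{-n})$ for every $n$. Note that $e^{-T}$ is negligible.

\subsection{The truncated dynamics}\label{sec:trunc}

We lift the positions to $\R^3$ and write the state as $Z=(x,s)$, with $x=(x_i)_i\in\R^N$ and $s=(y_i,z_i,\eta_i)_i$. Without interactions, $\dot x=x$ and $\dot s=\Gamma s$, where $\Gamma$ is diagonal with entries $-1$ and $0$. We condition on $s(0)$, so that $x(0)$ is the only random variable.

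For a given flow, a \emph{piece at time $t$} is an open set of values of $x(0)$ with the following properties. The map $x(0)\mapsto x(t)$ sends it diffeomorphically onto an open cube of the grid $\delta\Z^N$. On this cube, the function $\psi$ defined by $s(t)=\psi(x(t))$ and the density $\mu$ of $x(t)$ satisfy
\[
|\nabla\psi|\le1,\qquad|\nabla^2\psi|\le\delta^{-1/2},\qquad|\nabla\log\mu|\le\delta^{-1/2} .
\]
By uniqueness of local inverses, two pieces at the same time are equal or disjoint.

The \emph{truncated flow} has the interaction field
\[
\hat W=W\prod_{i<j}\big(1-\chi((X_i-X_j)/\rho)\big).
\]
It is defined for all times, and $\hat W=W$ when $d\ge2\rho$. By Lemma~\ref{lem:hydro}, $\|\hat W\|_{C^2}\le CN\rho^{-2}$.

We now start the truncated flow from a piece at time $t_0$, and condition on this piece. Let $\bar s(t)$ be the evolution, without interactions, of the value of $s(t_0)$ at the centre of the cube. We denote by $\bar X_i(t)$ and $\bar\eta_i$ the positions and orientations in the state $(x(t),\bar s(t))$.

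\begin{lemma}\label{lem:pieces}
Let $t\in[t_0+T,t_0+3T]$.
\begin{enumerate}
\item[(i)] We have $|s-\bar s|\le\iota$ on $[t_0,t]$.
\item[(ii)] Up to a negligible set, the piece is a union of pieces at time $t$. On each of them, $Z(t')$ varies by at most $C\delta e^{t'-t}$, for $t'\in[t_0,t]$.
\item[(iii)] If $g:\T_t^N\to\R$ has Lipschitz norm at most a power of $L$, then, up to a negligible error,
\[
\Big|\E\,g(\bar X(t))-\fint g\Big|\le C\iota\fint|g| .
\]
\item[(iv)] For $t_0+\frac15\log L\le t'\le t_0+2T_1$, we have $\P(d(t')\le CR)\le L^{-3/20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=3T\|\hat W\|_{C^2}$, so that $NI\ll\iota$. Duhamel's formula gives (i). Denote by $\partial$ the derivative with respect to $x(t_0)$. Gronwall's lemma gives, for $0\le\varsigma\le3T$,
\begin{equation}\label{derivatives}
\begin{gathered}
|e^{-\varsigma}\partial x(t_0+\varsigma)-\mathrm{Id}|\le CI,\qquad|\partial s(t_0+\varsigma)|\le1+CIe^\varsigma,\\
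|\partial^2Z(t_0+\varsigma)|\le C\big(Ie^{2\varsigma}+\delta^{-1/2}e^\varsigma\big).
\end{gathered}
\end{equation}
Hence $x(t_0)\mapsto x(t_0+\varsigma)$ is injective, and its image lies between two concentric cubes of sides $\delta e^\varsigma(1\pm CI)$. The density on the image is constant up to a factor $1+O(\iota)$. For $\varsigma\ge T$, the new graph and density satisfy
\[
|\nabla\psi|+|\nabla^2\psi|+|\nabla\log\mu|\le CN(I+\delta^{-1/2}e^{-T})\le1 .
\]
The grid cubes that meet the boundary of the image carry a mass $O(Ne^{-T})$. This proves (ii).

For (iii), we may assume $g\ge0$. By the preceding comparison, it suffices to treat the case where the $x_i$ are independent and uniform on intervals of length at least $\frac12\delta e^T$. By \eqref{H1}, every nonzero frequency $\nu$ of $\T_t$ satisfies $|\nu_x|\ge cL^{-3}|\nu|^{-2}$. If $|\nu|$ is at most a power of $L$, the average of the corresponding character along such an interval is negligible. Given $n$, we approximate $g$ in the variable $X_i$, within $L^{-n}$, by a trigonometric polynomial with such frequencies. Doing so for one particle after the other gives (iii).

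For (iv), assume first that $t'\le t_0+3T$. The law of $x(t')$ is at most twice the uniform law on a cube of side $l\ge\delta L^{1/5}$, and the other coordinates are fixed up to $\iota$. A segment of length $l$ meets the $CR$-neighbourhood of $\Lambda_{t'}$ in a set of measure $O(R(1+l/L))$. The probability is thus at most $CN^2R\,\delta^{-1}L^{-1/5}\le L^{-3/20}$. For later times, we first apply (ii) repeatedly.
\end{proof}

Comparing with Lipschitz functions from above and below, we can also apply (iii) when $g$ jumps across the boundary of a box or a ball.

We call a truncated trajectory \emph{isolated} if the following holds on $[t_0+T,t_0+2T_1]$. The times at which $d\le R$, if any, lie in an interval of length $\frac15\log L+2$. They concern a single pair and a single periodic image, and at these times all other distances exceed $cL^{1/2}$.

\begin{lemma}\label{lem:isolated}
The truncated trajectory is isolated outside an event of probability $L^{-3-1/25}$.
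\end{lemma}

\begin{proof}
Distances of order $R$ or more change by a bounded factor in unit time, so it suffices to consider integer times, with $CR$ in place of $R$. By (ii) and (iii), we have $\P(d(t)\le CR)\le CN^2R^3L^{-3}$. The probability that, in addition, a second pair is within $L^{1/2}$ is at most $CN^4R^3L^{-9/2}$. Next, cut into pieces at time $t$ and apply (iv). The probability that $d\le CR$ both at $t$ and at a given $t'\ge t+\frac15\log L$ is at most $CN^2R^3L^{-3-3/20}$. We sum over $O(T_1^2)$ pairs of times. It remains to observe that, during a time at most $\frac14\log L$, a distance of at least $cL^{1/2}$ stays larger than $cL^{1/4}>R$.
\end{proof}

\subsection{Passage through an encounter}\label{sec:passage}

Assume now that $t_0\in T\Z$. We subdivide the initial piece successively at the times $t_0+lT$, $l\in\mathbb N$. On the \emph{window} $[t_0+(l+1)T,t_0+(l+2)T)$, the quantities $\bar X_i,\bar\eta_i$ refer to the piece at time $t_0+lT$, which we call the piece of the window.

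Let $t_e\in P\Z$ belong to a window, let $i<j$, and let $(x',y',z')$ be a representative of $\bar X_i(t_e)-\bar X_j(t_e)$ modulo $\Lambda_{t_e}$, with $\rho^2\le|y'|<e^P\rho^2$. Put $p=(p_x,\rho^{-2}y',z')$. Here $p_x$ is chosen so that the incoming solution with data $(p,\bar\eta_i,\bar\eta_j)$ has first coordinate $x'$ at time $-2\log\rho$. As in Lemma~\ref{lem:distant},
\[
p_x=\rho^2x'+O(\rho^{-2}),\qquad\partial p_x/\partial x'=\rho^2\big(1+O(\rho^{-4})\big).
\]
We say that there is an \emph{entry} $(i,j,t_e)$ with datum $p$ if $p\in\mD_\rho$. The map $(x',y',z')\mapsto p$ has Jacobian $1+O(\rho^{-4})$. Therefore Lemma~\ref{lem:pieces}(iii) gives, for the functions $g$ allowed there and conditionally on the piece of the window,
\begin{equation}\label{flux}
\E\big[\mathbf 1_{\text{entry }(i,j,t_e)}\,g(p)\big]=L^{-3}\Big(\int_{\mD_\rho}g\dd p+O(\iota)\int_{\mD_\rho}|g|\dd p\Big)+\text{negligible}.
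\end{equation}

\begin{lemma}\label{lem:passage}
There are constants $C_1,C_2$ such that the following holds outside a negligible set. Suppose that the truncated trajectory is isolated and has an entry $(i,j,t_e)$, with $t_0+5T\le t_e\le t_0+T_1$, whose datum is within $\rho^{-C_1}$ of a regular one. Let it follow the true dynamics from $t_e$ to $t_e'=t_e+C_2\log\rho$. Then no particles touch, and the point belongs to a piece at time $t_e'$ contained in the piece of the window. At time $t_e'$, the relative $x$-coordinate of the pair exceeds $\rho^2$ in modulus, and $\eta_i,\eta_j$ are within $\rho^{-5}$ of the outgoing orientations $\eta_i^+,\eta_j^+$ of the pair system. The other orientations vary by at most $\rho^{-5}$ on $[t_e,t_e']$.
\end{lemma}

\begin{proof}
\emph{Step 1: Comparison up to the entry.} Let $t'\le t_e-T$ be the time of the piece of the window. Consider the solutions of the system with field $W^{ij}$ that are asymptotic to $\bar s$ as $t\to-\infty$. At time $t_e$ they form a graph over $x$. Let $Z^*$ be the one with $x^*(t_e)=x(t_e)$. On $[t',t_e]$, the pair is at distance at least $c\rho^2$, and all other distances exceed $R$. By Lemma~\ref{lem:hydro}, the two fields differ there by $O(NR^{-2})$ in $C^1$, and the Lipschitz constant of $W^{ij}$ has time integral $O(\rho^{-4})$. We write Duhamel's formula backward from $t_e$ for $x-x^*$, and forward from $t'$ for $s-s^*$. This gives
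\[
\sup_{[t',t_e]}|Z-Z^*|\le C(\delta+TNR^{-2})\le C\delta .
\]
The slope $Y=\nabla\psi$ of either graph solves the Riccati equation
\[
\dot Y=(\Gamma-\mathrm{Id})Y+\partial_xW_s+\partial_sW_s\,Y-Y(\partial_xW_x+\partial_sW_x\,Y),
\]
with the respective field. As $\Gamma\le0$ and the coefficients are small, this equation contracts at rate at least $\frac12$ on $\{|Y|\le2\}$. So the two slopes at time $t_e$ also differ by $O(\delta)$. We now replace $Z^*$ by the solution that corresponds to the nearby regular datum. This changes the point and the slope by at most $\rho^{C-C_1}$.

\smallskip
\emph{Step 2: The graph through $Z^*$ after the encounter.} From time $t_e+12\log\rho$ on, the pair recedes exponentially, and the derivatives of $W^{ij}$ along $Z^*$ are at most $\rho^Ce^{-2(t-t_e)}$. Together with regularity, this shows that along the graph
\[
\frac{\partial x^*(t)}{\partial x(t_e)}=e^{t-t_e}\,\mathsf T(t),\qquad|\mathsf T(t)|+\Big|\frac{\partial s^*(t)}{\partial x(t_e)}\Big|\le\rho^C .
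\]
The matrix $\mathsf T$ is the identity on the other particles. By translation invariance, it is also the identity on a common shift of $x_i$ and $x_j$. It is therefore triangular, and its remaining diagonal entry, for the relative coordinate, is
\[
\big(1+O(\rho^{-4})\big)\,\partial x^+/\partial p_x+O(\rho^Ce^{-2(t-t_e)}).
\]
Since $|\partial x^+/\partial p_x|\ge\rho^{-a}$, we can fix $C_2$ so large that at time $t_e'$ the inverse of $\partial x^*/\partial x(t_e)$ and the slope of the graph both have norm at most $\frac12$. We also take $C_2$ so large that the orientations are within $\rho^{-6}$ of their limits, and the relative $x$-coordinate exceeds $2\rho^2$ in modulus.

\smallskip
\emph{Step 3: Perturbation.} On $[t_e,t_e']$, the linearized flow along $Z^*$ is bounded by $\rho^C$. In a tube of radius $\rho^{-C}$ around $Z^*$, the gap is at least $\frac12\rho^{-a}$ and the other distances exceed $R$. By Lemma~\ref{lem:hydro}, $W$ and $W^{ij}$ have $C^2$ norms at most $\rho^C$ in this tube, and differ by at most $\delta$ in $C^1$. Here $C$ does not depend on $C_1$.

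Consider the points of the true graph whose coordinate $x(t_e)$ is within $\rho^{-C_1}$ of the given one. Outside a negligible set, they all come from the piece of the window. For $C_1$ large, Duhamel's formula and a continuity argument show that their trajectories and linearized flows stay within $\rho^{C-C_1}$ of those of $Z^*$. The second derivatives of the flow are at most $\rho^C$. By Step 2 and the inverse function theorem, the image at time $t_e'$ contains a graph over a ball of radius $\frac12\rho^{-C_1}\gg\delta$ around the given point. It has $|\nabla\psi|\le1$ and $|\nabla^2\psi|+|\nabla\log\mu|\le\rho^C\le\delta^{-1/2}$. The grid cube containing the point is the required piece. The other claims follow from the closeness to $Z^*$.
\end{proof}

The same perturbation argument, applied to the pair system alone, shows that the data within $\rho^{-C_1}$ of the regular set scatter, and that $|\nabla_p\eta^+|\le\rho^C$ there.

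\subsection{One time step}\label{sec:step}

Let $t_n=nT_1$. The \emph{modified flow} follows the truncated dynamics on the intervals $[t_n,t_n+2T]$, and the true dynamics elsewhere. The purpose of these intervals is to let a new piece stretch. We will see that they do not alter the trajectory, with high probability. Fix $\varphi\in C^2(\Sp)$, and set $\Phi=\frac1N\sum_i\varphi(\eta_i)$.

\begin{proposition}\label{prop:step}
Condition on a piece of the modified flow at time $t_n$. Let $f$ be the empirical measure of the orientations at its centre, and $\Delta=\Phi(t_{n+1}+2T)-\Phi(t_n+2T)$. There is an event $\mG$, with $\P(\mG^c)=o(\phi T_1)$, on which:
\begin{enumerate}
\item[(a)] the modified flow exists up to time $t_{n+1}+2T$, and $d>2\rho$ on $[t_{n+1},t_{n+1}+2T]$;
\item[(b)] the point belongs to a piece at time $t_{n+1}$, contained in the given one, on which $(\eta_i(t_n+2T))_i$ varies by at most $L^{-10}$;
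\item[(c)] all but at most two of the $\eta_i$ vary by $o(1)$ on $[t_n,t_{n+1}+2T]$.
\end{enumerate}
Moreover,
\begin{equation}\label{increments}
\E[\mathbf 1_\mG\Delta]=\phi T_1\big(\langle f\otimes f,Q\varphi\rangle+o(1)\big),\qquad\E[\mathbf 1_\mG\Delta^2]=o(\phi T_1).
\end{equation}
All error terms are uniform in $n$ and in the piece.
\end{proposition}

\begin{proof}
We take $n=0$ to simplify the notation. Entries refer to the truncated trajectory on $[t_0+T,t_1+2T)$. By \eqref{flux}, their expected number is $O(\phi T_1N\rho^3)$. Let $\zeta(p)=(1-\rho^{C_1}r(p))_+$, where $r(p)$ is the distance from $p$ to the regular set. Then $\int_{\mD_\rho}(1-\zeta)\le m(\rho)$.

\smallskip
\emph{Step 1: Construction of $\mG$.} We remove the negligible sets met above, and the following events.
\begin{enumerate}
\item[(E1)] The truncated trajectory is not isolated. This has probability at most $L^{-3-1/25}$.
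\item[(E2)] At a time in $P\Z$, some relative position $(x',y',z')$ with $|x'|\le2K$ and $|z'|\le2K\rho$ has $|y'|$ within $C\iota$ of $\rho^2$ or $e^P\rho^2$. By Lemma~\ref{lem:pieces}(iii), this has probability $O(\phi T_1N\iota\rho)$.
\item[(E3)] There is an entry before $t_0+5T$ or after $t_1-3T$. This has probability $O(\phi TN\rho^3)$.
\item[(E4)] There is an entry with $\zeta(p)=0$. By \eqref{flux}, this has probability $O(\phi T_1Nm(\rho))$, up to a negligible term.
\end{enumerate}
All these probabilities are $o(\phi T_1)$, by \eqref{Nstar}.

Suppose that a pair comes within distance $3\rho$ at a time $t\in[t_0+2T,t_1+2T]$, and follow it backward. Its coordinates $x$ and $z$ remain $O(\rho)$. By isolation, $|y|$ reaches the size $\rho^2$ within a time $O(\log L)$. This takes a time at least $\log\rho-C$, so that then $x=O(1)$. Outside (E2), this produces an entry. Also, outside (E1) and (E2), there is at most one entry.

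If there is no entry, the modified and truncated trajectories coincide. Properties (a) and (b) then follow by iterating Lemma~\ref{lem:pieces}(ii). Indeed, all trajectories in the final piece stay within $O(\delta)$ of the given one, so that they do not feel the truncation. The final piece is contained in a piece at time $t_0+3T$, on which $Z(t_0+2T)$ varies by $O(e^{-T})$.

If there is an entry, we apply Lemma~\ref{lem:passage}, and restart the truncated flow from the piece at time $t_e'$. Until $t_e'+\frac15\log L$, the pair recedes exponentially, and the other distances exceed $R$, because they were at least $cL^{1/2}$ at time $t_e$. We remove one more event.
\begin{enumerate}
\item[(E5)] The restarted trajectory has $d\le R$ at some time in $[t_e'+\frac15\log L,t_1+2T]$.
\end{enumerate}
By Lemma~\ref{lem:pieces}(iv), its conditional probability is $O(T_1L^{-3/20})$. For fixed $(i,j,t_e)$, the pieces at time $t_e'$ are disjoint and lie in the event $\{d_{ij}(t_e)\le C\rho^2\}$. So (E5) has probability at most $\rho^CL^{-3-3/20}$. Outside (E5), the restarted trajectory is the modified one, and (a) and (b) follow as before. This defines $\mG$.

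By Lemma~\ref{lem:hydro}(ii), we have $|\hat\theta_i|\le CN(\rho+d)^{-3}$. Along an isolated truncated trajectory, all orientations therefore vary by at most
\begin{equation}\label{small}
CNT\rho^{-3}+CNT_1R^{-3}\le\rho^{-2} .
\end{equation}
Together with Lemma~\ref{lem:passage}, and the same bound after $t_e'$, this gives (c). It also shows that the orientations $\bar\eta_i$ of all windows are $o(1)$-close to those defining $f$, outside an event of probability $o(1)$. As $V$ and $Q\varphi$ are uniformly continuous, we need not distinguish between them below.

\smallskip
\emph{Step 2: The truncated increment.} Let $\hat\Delta$ be the analogue of $\Delta$ for the truncated flow, and $\chi_{ij}=\chi((X_i-X_j)/\rho)$. By Lemma~\ref{lem:hydro}(ii) and Lemma~\ref{lem:pieces},
\[
\E\Big|\hat\theta_i-\alpha\phi\,e(\eta_i)-\sum_{j\ne i}(1-\chi_{ij})\Theta_{ij}^{\rm per}\Big|\le C\big(L^{-3}+N^4\rho^{-1}L^{-3}+N^3\rho^3L^{-6}\log L\big)=o(\phi).
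\]
The last term accounts for the truncation by another pair. Here we have used that $N\to\infty$. Moreover, $\E\sum_j(\rho+d_{ij})^{-3}\le C\phi\log L$. Replacing $(X,\eta)$ by $(\bar X,\bar\eta)$ and applying Lemma~\ref{lem:pieces}(iii) thus costs $O(\iota\phi\log L)=o(\phi)$.

It remains to integrate over the torus. For $\Sigma$ symmetric and trace-free, the Fourier symbol of $\nabla^2G\,\Sigma$ is $-\Sigma\nu\otimes\nu+(\nu\cdot\Sigma\nu)\,\nu\otimes\nu$ on the unit sphere. Its average is $-\frac13\Sigma+\frac2{15}\Sigma=-\frac15\Sigma$. The distribution $\nabla^2G_t$ has mean zero, and $\nabla^2(G_t-G)=O(L^{-3})$ near the origin. Hence
\[
\int_{\T_t}(1-\chi(q/\rho))\nabla^2G_t\,\Sigma\dd q=-\big\langle\nabla^2G_t\,\Sigma,\chi(\cdot/\rho)\big\rangle=\tfrac15\Sigma+O(\rho^3L^{-3}).
\]
We integrate in time over the windows, whose length is a multiple of $P$, and obtain
\begin{equation}\label{meanhat}
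\E\hat\Delta=\phi T_1\big(\langle f\otimes f,V\cdot\nabla\varphi\rangle+o(1)\big),\qquad\E|\hat\Delta|\le C\phi T_1\log L .
\end{equation}
As $\hat\Delta$ is bounded, the first relation also holds for $\E[\mathbf 1_\mG\hat\Delta]$.

\smallskip
\emph{Step 3: The contribution of an entry.} On $\mG$, we have $\Delta=\hat\Delta$ unless there is an entry. If there is one, the pair is at distance at least $c\rho^2$ outside $[t_e,t_e']$, and approaches or recedes exponentially while within distance $R$. Lemma~\ref{lem:passage} then yields
\begin{equation}\label{jump}
\Delta=\frac1N\big(\varphi(\eta_i^+)-\varphi(\bar\eta_i)+\varphi(\eta_j^+)-\varphi(\bar\eta_j)\big)+O(\rho^{-5}).
\end{equation}
Along the truncated trajectory, the relative position satisfies $|\dot q-Aq|\le CN(\rho+|q|)^{-2}$ while $|q|\le R$. For $|p_x|\ge1$, the proof of Lemma~\ref{lem:distant}(i) applies with $\rho+|q|$ in place of $|q|$. It shows that $q$ follows $q^0$, up to the shift of time, with error $CN\rho^{-1}\log\rho\,(\rho+|q^0|)$. By Lemma~\ref{lem:hydro}(ii), we conclude that
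\[
\hat\Delta=\frac1N\big(\kappa_\rho(p,\bar\eta_i,\bar\eta_j)\cdot\nabla\varphi(\bar\eta_i)+\kappa_\rho(-p,\bar\eta_j,\bar\eta_i)\cdot\nabla\varphi(\bar\eta_j)\big)+O(N^2\rho^{-4}\log^2\rho).
\]
For $|p_x|<1$ we simply use $|\hat\Delta|\le C\rho^{-2}$, from \eqref{small}; these data have measure $O(\rho)$. By \eqref{flux}, all these errors have expectation $o(\phi T_1)$. Now set
\[
g(p,\eta,\eta_*)=\zeta(p)\Big(\varphi(\eta^+)-\varphi(\eta)-\mathbf 1_{|p_x|\ge1}\,\kappa_\rho\cdot\nabla\varphi(\eta)\Big).
\]
This function is bounded, and $\rho^C$-Lipschitz apart from its jump at $|p_x|=1$. Inserting the factor $\zeta$ costs $O(\phi T_1Nm(\rho))$ in expectation. Therefore
\[
\E[\mathbf 1_\mG(\Delta-\hat\Delta)]=\frac1N\,\E\sum_{\text{entries}}\big(g(p,\bar\eta_i,\bar\eta_j)+g(-p,\bar\eta_j,\bar\eta_i)\big)+o(\phi T_1),
\]
where the sum is over $t_e\in[t_0+2T,t_1+2T)$. We have dropped $\mathbf 1_\mG$ on the right-hand side. This is allowed because there are at most $CT_1N^2$ entries on (E1), and at most two otherwise. By \eqref{kappa} and Lemma~\ref{lem:Q}, we have $\int_{\mD_\rho}|g|\le C\log\rho$ and
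\[
\frac1P\int_{\mD_\rho}g\dd p=Q\varphi-V\cdot\nabla\varphi+o(1),
\]
uniformly in $(\eta,\eta_*)$. We apply \eqref{flux}, and sum over the $T_1/P$ entry times and over the pairs. Adding \eqref{meanhat} gives the first relation in \eqref{increments}.

\smallskip
\emph{Step 4: The variance.} By \eqref{small} and \eqref{meanhat}, the trajectories without entry contribute at most $C\rho^{-2}\phi T_1\log L$. For the others, we use \eqref{jump}, then \eqref{flux} for $\zeta|\eta^+-\eta|^2$ and for $1-\zeta$, and finally \eqref{moments}. They contribute at most $C\phi T_1(N^{-1}+Nm(\rho)+N\rho^{-7})$. Both bounds are $o(\phi T_1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

By Lemma~\ref{lem:m}, $N_*\to\infty$. We lift the initial positions to a fundamental parallelepiped. Up to a set of probability $O(N\delta/L)$, the law of $x(0)$ given $s(0)$ splits into a family $\mathcal P_0$ of pieces, with constant $\psi$ and $\mu$.

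Moreover, $d>2\rho$ on $[0,2T]$ with probability tending to one. To see this, extend the truncated field by zero to negative times. The positions at time $-T$ are then uniform as well, and we apply Lemma~\ref{lem:pieces}(iii) to pieces at time $-T$.

Given $\mathcal P_n$, let $\mathcal P_{n+1}$ consist of all pieces at time $t_{n+1}$ that lie in a member of $\mathcal P_n$, and on which the orientations at time $t_n+2T$ vary by at most $L^{-10}$. Let $G_n$ be the union of $\mathcal P_n$, and let $\mathcal F_n$ be generated by $s(0)$ and $\mathcal P_0,\dots,\mathcal P_n$. We need $O(1/(\phi T_1))$ steps. By Proposition~\ref{prop:step}, the events $\mG$ occur at all of them with probability tending to one. In that case, (a) shows that the modified trajectory is the true one. In particular, no particles touch.

Denote by $\Delta_n$ and $f_n$ the quantities of Proposition~\ref{prop:step} at step $n$, and set
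\[
H_n=\mathbf 1_{G_{n+2}}\Delta_n-\mathbf 1_{G_n}\,\phi T_1\langle f_n\otimes f_n,Q\varphi\rangle .
\]
The increment $\Delta_n$ is bounded, and $\P(G_n\setminus G_{n+2}\mid\mathcal F_n)=o(\phi T_1)$. Hence \eqref{increments} gives
\[
\E[H_n\mid\mathcal F_n]=o(\phi T_1),\qquad\E[H_n^2\mid\mathcal F_n]=o(\phi T_1).
\]
By construction, $|H_n-\E[H_n\mid\mathcal F_{n+2}]|\le CL^{-10}$. The variables $\E[H_n\mid\mathcal F_{n+2}]-\E[H_n\mid\mathcal F_n]$ are martingale differences along even $n$, and also along odd $n$. Their variances sum to $o(1)$. By Doob's inequality, the partial sums of $H_n$ tend to zero in probability, uniformly over the range of $n$ considered.

By (c), throughout the $n$-th step $f_N$ stays within $o(1)$ of $f_n$ in Wasserstein distance. As $Q\varphi$ is uniformly continuous and $\phi T_1\to0$, we obtain \eqref{conv}. The integral in \eqref{conv} is uniformly Lipschitz in $\tau$, which gives tightness. The continuity of $Q\varphi$ allows us to pass to the limit. \qed

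\section{Proof of the results for the two classes of particles}\label{sec:examples}

By \eqref{Nstar}, a bound $m(\rho)\le C\rho^{-1/4}$ for some exponent $a$ allows us to take $N_*=L^\gamma$.

\subsection{Proof of Theorem~\ref{thm:shapes}}

We use $q/\lambda$ as the position variable, and still call it $q$. Consider \eqref{reflections} in the whole space, for two single particles carrying the forces $\pm\mathsf F$. These forces are $O(\lambda)$. Each particle responds to its own force through $M_{\rm tr}$, without rotating, because $\mB=-\mB$. At distances of order $\lambda$ or more, it creates a velocity $O(1)$ and a velocity gradient $O(1/\lambda)$. Thus, on $\{|q|_A\ge\frac12\}$, the pair system reads
\[
\dot q=Aq+k(|q|_A)\,q+O(1/\lambda),\qquad\dot\eta=O(1/\lambda),\qquad\dot\eta_*=O(1/\lambda),
\]
with errors in $C^1$. As $k(1)=2$, we have $\frac{\mathrm d}{\mathrm dt}|q|_A>0$ when $|q|_A=1$. Incoming solutions therefore stay in $\{|q|_A\ge1\}$. They are global, their gap is bounded below, and their linearized flow grows at most exponentially.

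For a tangent vector $v$, let $\mathcal Q=v_x^2-v_y^2-v_z^2-|v_\eta|^2-|v_{\eta_*}|^2$. Write $r=|q|_A$ and $n=q/r$. Along the linearized flow, and as long as $\mathcal Q\ge0$,
\begin{align*}
\tfrac12\dot{\mathcal Q}&=v_x^2+v_y^2+k\,(v_x^2-v_y^2-v_z^2)+rk'\big((n_xv_x)^2-(n_yv_y+n_zv_z)^2\big)+O(|v|^2/\lambda)\\
&\ge\big(\tfrac12-C/\lambda\big)v_x^2\ge\tfrac13\mathcal Q .
\end{align*}
Let $v$ be the derivative of the incoming solution with respect to $p_x$. At a fixed, very negative time we have $\mathcal Q\ge c>0$, uniformly in the data. It follows that $v_x(t)\ge ce^{t/3}$ and $|v|\le\sqrt2\,v_x$ at all later times. Once the pair recedes, $e^{-t}v_x$ changes only by a bounded factor. So $\partial x^+/\partial p_x>0$ at every scattering datum. A solution that does not scatter has bounded $x(t)$, so for fixed $(p_y,p_z)$ at most one $p_x$ fails to scatter. This proves \eqref{H4}.

Finally, for fixed $(p_y,p_z)$, the condition $|x(10\log\rho)|\ge\rho^2$ fails on a set of measure $O(\rho^{2-10/3})$. Where it holds, $\partial x^+/\partial p_x\ge c\rho^{10/3-10}$. Hence $m(\rho)\le C\rho^{-1/3}$ for $a$ large. \qed

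\subsection{Proof of Theorem~\ref{thm:spheres}}

\emph{Step 1: The pair system.} Let $r=|q|$ and $n=q/r$. For two unit spheres in the flow $Eq$, linearity and symmetry give
\[
\dot q=Eq-\big(\mathsf A(r)\,n\otimes n+\mathsf B(r)(\mathrm{Id}-n\otimes n)\big)Eq,\qquad\dot\eta=\mathsf C(r)\,(n\times En)\times\eta .
\]
By Lemma~\ref{lem:hydro}, the three functions are $O(r^{-3})$, and their derivatives are $O(1+(r-2)^{-C})$. We use the following properties from Batchelor and Green \cite{BG1}; see also \cite{KK}. For $r>2$,
\begin{equation}\label{BG}
1-\mathsf A(r)\simeq\min\{1,r-2\},\qquad0\le\mathsf B(r)\le\tfrac12,\qquad\mathsf B\text{ is nonincreasing}.
\end{equation}
Near contact, one has $1-\mathsf A\sim4.077\,(r-2)$ and $\mathsf B\to0.406$.

Following the integration of the trajectories in \cite{BG1}, we define $\hat r(r)$ by
\[
\frac{\mathrm d\log\hat r}{\mathrm dr}=\frac{1-\mathsf B}{r(1-\mathsf A)},\qquad\hat r/r\to1\quad\text{as }r\to\infty .
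\]
This is a diffeomorphism from $(2,\infty)$ onto $(0,\infty)$. It satisfies $\hat r\le Cr$, and near contact $\hat r$ lies between two positive powers of $r-2$. The vector $\hat q=\hat r\,n$ solves $\dot{\hat q}=(1-\mathsf B)E\hat q$. Regard $\mathsf b=\mathsf B/(1-\mathsf B)$ as a function of $\hat r$. It is nonincreasing, and $0\le\mathsf b\le\min\{1,C\hat r^{-3}\}$. The incoming solution is
\[
\hat q(t)=e^{\varsigma E}p,\qquad t=\varsigma+\int_{-\infty}^\varsigma\mathsf b(|e^{\varsigma'E}p|)\dd\varsigma' .
\]
For $p_x\ne0$ it scatters, with
\[
x^+=p_xe^{-\mathsf d},\qquad\mathsf d=\int_\R\mathsf b(|e^{\varsigma E}p|)\dd\varsigma\le C+\log^+\frac1{|p_x|} .
\]
The delay $\mathsf d$ is nonincreasing in $|p_x|$. Hence $\partial x^+/\partial p_x\ge e^{-\mathsf d}\ge c\min\{1,|p_x|\}$, which proves \eqref{H4}.

Suppose that $|p_x|\ge\rho^{-3}$. Then $\hat r\ge\rho^{-3/2}$ at all times, so that the gap is at least $\rho^{-C}$. Moreover, $|x(10\log\rho)|\ge c\rho^4$. Along the solution, the conjugacy $q\mapsto\hat q$, its inverse, the change of time and the angular velocity all have derivatives at most $\rho^C$. The same then holds for the flow on $[-2\log\rho,10\log\rho]$, since $\eta$ evolves by rotations. Thus $p$ is regular for $a$ large, and $m(\rho)\le C\rho^{-2}$.

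\smallskip
\emph{Step 2: The operator $\mL$.} For the ball, $V_t=0$ and $\Theta=\frac52|q|^{-5}(q\times Eq)\times\eta$. Hence $\kappa_1=\vartheta(p)\times\eta$, where
\[
\vartheta(p)=\frac52\int_\R\frac{1-\chi(q^0)}{|q^0|^5}\,\big(e^{-t}p_yp_z,\ e^tp_xp_z,\ -2p_xp_y\big)\dd t .
\]
Each component is odd in a coordinate of $p$, and so integrates to zero over the sets in \eqref{doi}. Thus $Q\varphi=\alpha\,e\cdot\nabla\varphi+\mL\varphi$ does not depend on $\eta_*$, and \eqref{boltzmann} is \eqref{doi}.

Rotations preserve the $L^2$ norm and the space $\mathcal H_l$ of spherical harmonics of degree $l$. So $\mL\mathcal H_l\subset\mathcal H_l$, and
\[
-\int_{\Sp}\varphi\,\mL\varphi=\frac12\int_\mD\|\varphi\circ\mathsf R_p-\varphi\|_{L^2}^2\dd p .
\]
Let $\varphi\in\mathcal H_l$, with $l\ge1$ and $\|\varphi\|_{L^2}=1$. The integrand is at most $C\min\{1,l^2|\mathsf R_p-\mathrm{Id}|^2\}$. The region $b\le Kl^{1/3}$ has measure $O(l)$. By Lemma~\ref{lem:distant} and \eqref{kappa}, its complement also contributes $O(l)$.

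For the lower bound, we restrict to the region where $p_z^2\le|p_x|\le2p_z^2$ and $b\ge K'l^{1/3}$, with $K'$ large. There each component of $\vartheta$ has modulus comparable to $b^{-3}$. With $\mathbf L=\xi\times\nabla$, Lemma~\ref{lem:distant}(i) gives
\[
\|\varphi\circ\mathsf R_p-\varphi-\vartheta\cdot\mathbf L\varphi\|_{L^2}\le Clb^{-3}\big(b^{-1}\log^2b+lb^{-3}\big).
\]
Averaging over the signs of $p_x,p_y,p_z$ turns $\|\vartheta\cdot\mathbf L\varphi\|^2$ into $\sum_{j=1}^3\vartheta_j^2\|\mathbf L_j\varphi\|^2\ge cl^2b^{-6}$. This dominates the error for $K'$ large, and its integral over the region is at least $cl$. This proves \eqref{half}.

\smallskip
\emph{Step 3: Uniqueness and relaxation.} The operator $\mL$ is dissipative and commutes with the Laplacian. The usual $H^n$ energy estimates for transport equations therefore apply to the Galerkin approximations, in spherical harmonics, of the backward equation
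\[
\partial_\tau\varphi+\alpha\,e\cdot\nabla\varphi+\mL\varphi=0 .
\]
Hence it has a smooth solution for every smooth final datum. Testing \eqref{doi} with these solutions shows that measure-valued solutions are unique. Theorem~\ref{thm:main} then gives the convergence of $f_N$. If $\alpha=0$, then by \eqref{half} the component of $f$ in $\mathcal H_l$ decays at least like $e^{-cl\tau}$, which proves the last claim.

Steps 2 and 3 apply without change to spheres with the force \eqref{force}, for which Theorem~\ref{thm:shapes} replaces Step 1. \qed

\end{document}
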